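# A homological Weyl law for the area functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** The volume spectrum records the levels of area at which the homology of the space of mod 2 hypersurface cycles appears. We show that, asymptotically, it accounts for all the homology of the sublevel sets. On every closed Riemannian manifold, a null-homologous family of cycles of area at most $L$ bounds a family of area at most $L+O(L^{1/5}\log L)$, whatever its number of parameters. More generally, we compute the persistent Betti numbers of area, up to a bounded shift in the level, from a single function of one variable.

## 1. Introduction

The volume spectrum of a closed Riemannian manifold $(M^{n+1},g)$ is a sequence $\omega_1\le\omega_2\le\cdots$ of min-max values of area. Let $\mathcal Z$ be the space of mod 2 $n$-cycles that bound in $M$, with the flat topology, and let $\mathcal Z^L$ consist of those of area at most $L$. By Almgren's theorem [Alm62], $\mathcal Z$ has the weak homotopy type of $\mathbb{RP}^\infty$. The *$p$-width* $\omega_p$ is the level at which the generator of $H_p(\mathcal Z;\mathbb Z_2)$ first appears in $\mathcal Z^L$.

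Gromov [Gro88] proposed the widths as a nonlinear counterpart of Laplace eigenvalues. After work of Gromov and Guth [Gut09] on their growth, Liokumovich–Marques–Neves [LMN18] proved the Weyl law
$$\omega_p\sim W(p):=a(n)\operatorname{vol}(M)^{\frac n{n+1}}p^{\frac1{n+1}}.$$
The widths underlie the solution of Yau's conjecture [Son23] and the Morse theory of minimal hypersurfaces [Zho20, MN21].

For the Rayleigh quotient, the sublevel sets are homotopy equivalent to projective spaces, so the eigenvalues describe their topology completely. For area this fails. A strictly stable separating hypersurface, for example, creates an extra class in degree zero.

Such extra classes enter the Betti numbers in the Morse inequalities of Marques–Montezuma–Neves [MMN20]. They also matter in the restrictive homological min-max theory that Chu–Li [CL23] used to prove $\omega_{13}(S^3)<8\pi$ and their strong multiplicity one theorems. There, two sweepouts are equivalent only if a cobordism between them obeys an area bound. This raises a question: how long can the extra homology survive?

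**Theorem 1.1 (Homological Weyl law).** *Let $(M^{n+1},g)$ be a closed connected Riemannian manifold with $n\ge1$. There is $C=C(M,g)$ such that, for all $L\ge2$ and $k\ge0$, every class in $H_k(\mathcal Z^L)$ that vanishes in $H_k(\mathcal Z)$ already vanishes in $H_k(\mathcal Z^{L+\Delta})$, where*
$$\Delta=CL^{1/5}\log L .$$
*The coefficients may be $\mathbb Z_2$ or $\mathbb Z$. If $g$ is flat, one may take $\Delta=C$.*

Thus, if $L\geq 2$ and $\omega_p<L<\omega_{p+1}$, the image of $H_*(\mathcal Z^L;\mathbb Z_2)$ in $H_*(\mathcal Z^{L+\Delta};\mathbb Z_2)$ is isomorphic to $H_*(\mathbb{RP}^p;\mathbb Z_2)$. We have not been able to decide whether $\Delta$ can be taken bounded for every metric.

The point of the theorem is that $\Delta=o(L)$ *uniformly in $k$*. The Gysin sequence of the double cover of $\mathcal Z$ easily gives $\Delta=C(k+1)$. But sweepouts of area $L$ can have about $L^{n+1}$ parameters, and for them that bound is far larger than $L$.

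For $z\in H_k(\mathcal Z^L;\mathbb Z_2)$ and $\delta>0$, let $\mathbf L^\delta(z)$ be the infimum of those $a\ge 0$ for which $z$ is homologous in $\mathcal Z^{L+\delta}$ to a cycle in $\mathcal Z^a$. This is the restrictive width of [CL23], here taken in the flat topology.

**Corollary 1.2.** *There is $C=C(M,g)$ such that, if $k\geq 1$, $L\geq 2$ and $\delta\ge CL^{1/5}\log L$, then $\mathbf L^\delta(z)$ equals $0$ or $\omega_k$.*

Theorem 1.1 comes from a more precise statement, whose error is bounded for every metric. In §4 we define a non-increasing function $\Upsilon:(0,\infty)\to[0,\infty)$. Heuristically, $\Upsilon(\mu)$ is the min-max value of
$$\text{area}-\mu\cdot(\text{number of parameters}).$$
Set $\phi_k(\mu)=\Upsilon(\mu)+(k+1)\mu$. For $a\le b$, define two numbers:

- $\operatorname{rk}_k(a,b)$ is the rank of $H_k(\mathcal Z^a;\mathbb Z_2)\to H_k(\mathcal Z^b;\mathbb Z_2)$.
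- $\mathrm w_k(a,b)$ is the number of components of $\{\phi_k\le b\}$ that meet $\{\phi_k\le a\}$. It counts wells in the graph of $\phi_k$.

**Theorem 1.3.** *There is $C=C(M,g)$ such that, for all $k\ge0$, $a\ge0$ and $b\ge a+C$,*
$$\operatorname{rk}_k(a,b+C)\le \mathrm w_k(a+C,b),\qquad \mathrm w_k(a,b+C)\le\operatorname{rk}_k(a+C,b).$$

The proof also identifies the widths with a Legendre transform of $\Upsilon$.

**Corollary 1.4.** *The difference $\omega_p-\inf\phi_p$ is bounded. Consequently, as $p\to\infty$ and uniformly in $q\ge p$,*
$$\omega_q-\omega_p=(1+o(1))\big(W(q)-W(p)\big)+O(1).$$

**Remark 1.5.** The $O(1)$ term is needed, since $\omega_p(S^2)=2\pi\lfloor\sqrt p\rfloor$ by Chodosh–Mantoulidis [CM23]. Our results do not evaluate $a(n)$ or any new individual width.

A different comparison with the linear theory is due to Talipov [Tal26], who recovers each width from families of nodal sets. Two of our algebraic ideas are borrowed from Floer theory. The function $\Upsilon$ is modeled on the Upsilon invariant of knots of Ozsváth–Stipsicz–Szabó [OSS17]; see also [KL16]. The depth used below is a variant of Usher's boundary depth, whose behavior under tensor products is studied in [Ush13].

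### 1.1. Main ideas

We work on the double cover of $\mathcal Z$, whose points are subsets of $M$ and whose involution is complementation. Cutting $M$ into pieces turns this space into a product, and changes area by at most the area of the cut.

**1.1.1. Theorem 1.3.** For each $\mu>0$, we filter an equivariant chain complex by area minus $\mu$ times degree. It has one essential class, born at level $\Upsilon(\mu)$. We call the longest lifetime of any other class the *depth*.

Under products, $\Upsilon$ adds, while the depth is at most the *maximum* of the depths of the factors. Very small cubes can be handled directly. Passing from cubes of side $r/2$ to a cube of side $r$ increases the depth by at most $Cr^n$, and these costs form a geometric series. Hence the depth of $M$ is bounded independently of $\mu$.

A cycle in $\mathcal Z^L$ therefore has an efficient filling for each $\mu$ separately. We glue these fillings along the $\mu$-axis. There is one $\mathbb Z_2$-valued obstruction for each well of $\phi_k$.

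**1.1.2. Theorem 1.1.** Additivity shows that $\Upsilon(\mu)$ is asymptotic to a positive multiple of $\mu^{-1/n}$, which is strictly convex. Comparing $M$ with its dilations shows that the remainder varies slowly. Two wells of $\phi_k$ therefore cannot be separated by a high barrier, and only the obstruction coming from $H_k(\mathcal Z)$ remains.

### 1.2. Organization

Section 2 fixes notation and states an interpolation lemma. Section 3 contains the algebra, and §4 constructs and estimates $\Upsilon$. Theorem 1.3 and Corollary 1.4 are proved in §5, and Theorem 1.1 and Corollary 1.2 in §6. Two technical proofs are postponed to §7.

# Part 1. Preparation work

## 2. Preliminaries

Coefficients are in $\mathbb Z_2$ unless stated otherwise. A *domain* is a precompact open subset of a Riemannian $(n+1)$-manifold. It need not be connected.

### 2.1. Notations

- $|\Gamma|$ is the $n$-dimensional Hausdorff measure of a set $\Gamma$.
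- $X(U)$ is the space of measurable subsets of a domain $U$ modulo null sets, with distance $\operatorname{vol}(E\triangle E')$.
- $\tau E=U\setminus E$. On chains, $\mathsf N=1+\tau$.
- $P(E;U)$ is the perimeter of $E$ in $U$, and $P(E)=P(E;M)$. It equals the measure of the essential boundary of $E$ in $U$ [Fed69, 4.5.6, 4.5.11].
- For $K>0$,
$$F_K(E;U)=\inf_{G\in X(U)}\big\{P(G;U)+K\operatorname{vol}(E\triangle G)\big\}.$$

The function $F_K$ is bounded, $K$-Lipschitz, $\tau$-invariant and non-decreasing in $K$. It satisfies $0\le F_K\le P$. As in [MN21], the space $X(U)$ is contracted by $E\mapsto E\cap\{\xi>s\}$, where $\xi$ is a Morse function.

We say that $\Gamma$ *cuts* $U$ into $U_1,\dots,U_l$ if these are disjoint open subsets of $U$ and $\Gamma=U\setminus\bigcup U_j$ has $|\Gamma|<\infty$. Then $X(U)=\prod X(U_j)$, and
$$\sum_jF_K(E;U_j)\le F_K(E;U)\le\sum_jF_K(E;U_j)+|\Gamma|,\tag{2.1}$$
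because the same inequalities hold for $P$.

### 2.2. Widths and towers

The boundary map identifies $\mathcal Z^L$ with the compact subset $\{P\le L\}/\tau$ of $X(M)/\tau$. Let $\bar\lambda$ be the class of the double cover $X(M)\to X(M)/\tau$. Then
$$\omega_p=\inf\{L:\langle\bar\lambda^p,z\rangle=1\text{ for some }z\in H_p(\mathcal Z^L)\}.$$
This agrees with the definitions using finer topologies; see [Zho17, §5] and [MN21].

A *tower* in a $\tau$-invariant subset $Y\subset X(M)$ is a sequence of singular chains $c_0,\dots,c_k$ in $Y$ with $\deg c_j=j$ and $\partial c_j=\mathsf Nc_{j-1}$. Each $c_j$ projects to a cycle $\bar c_j$ in $Y/\tau$, and the transfer sequence gives
$$\bar\lambda\frown[\bar c_j]=[\bar c_{j-1}].\tag{2.2}$$
In particular $\langle\bar\lambda^k,[\bar c_k]\rangle=\varepsilon(c_0)$, where $\varepsilon$ is the augmentation. Since $\tau$ acts freely, $\ker\mathsf N=\operatorname{im}\mathsf N$. It follows that every $k$-cycle in $Y/\tau$ is $\bar c_k$ for some tower.

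### 2.3. Interpolation

Put $\mathcal Z^L_K=\{F_K(\cdot\,;M)\le L\}/\tau$. This set contains $\mathcal Z^L$ and lies within distance $L/K$ of it. The next lemma is a form of Almgren–Pitts interpolation [Alm62, Pit81]. We prove it in §7.1.

**Lemma 2.1.** *Given $L$, $k$ and $\eta>0$, the following holds for all large $K$. Let $(Y,Y_0)$ be a finite simplicial pair of dimension at most $k$, and let $\Phi:(Y,Y_0)\to(\mathcal Z^L_K,\mathcal Z^L)$ be continuous. Then $\Phi$ is homotopic in $X(M)/\tau$, relative to $Y_0$, to a map into $\mathcal Z^{L+\eta}$. The homotopy moves points by less than $\eta$.*

## 3. Filtered complexes

Fix $\mu>0$ throughout this section.

### 3.1. Contractions

A *filtered complex* is a chain complex $S$ in degrees $\ge0$, together with a chain involution $\tau$, a homogeneous basis permuted by $\tau$, and a bounded $\tau$-invariant *level* $|\cdot|\ge0$ on the basis. The level of a chain is the largest level of its terms, with $|0|=-\infty$. We require $|\partial c|\le|c|$. We use three examples.

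- The complex $\mathbb Z_2$, in degree $0$ and level $0$.
- The singular complex $S(X,F)$ of a space with involution, where $F\geq 0$ is bounded, continuous and invariant. The level of a simplex is the maximum of $F$ on it.
- A tensor product, with the diagonal involution and the sum of the levels.

Let $u$ be a variable of degree $-1$. Let $\hat S_q$ consist of the possibly infinite series $c=\sum_{m\ge-q}c_mu^m$ with $c_m\in S_{q+m}$. This is the Tate complex of $S$, with differential and level
$$D=\partial+u\mathsf N,\qquad |c|_\mu=\sup_m\big(|c_m|-\mu m\big).$$

An *operator* $A:S\to S'$ of degree $e$ is a Laurent series $\sum_{m\ge m_0}A_mu^m$ of linear maps $A_m$ of degree $e+m$. These maps need not commute with $\tau$. We write $\|A\|\le a$ if
$$|A_mc|\le|c|+a+\mu m\quad\text{for all }c\text{ and }m.$$
Then $|Ac|_\mu\le|c|_\mu+a$, and such bounds add under composition. Note that $\|D\|\le0$. The rule $\delta A=DA+AD$ defines a derivation.

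**Definition 3.1.** A *contraction of type* $(a^-,a^+,b)$, with $b\ge0$, consists of operators $i:\mathbb Z_2\to S$ and $\pi:S\to\mathbb Z_2$ of degree $0$ and $h:S\to S$ of degree $1$ such that
$$\delta i=0,\qquad\delta\pi=0,\qquad\delta h=1+i\pi,$$
$$\|i\|\le a^+,\qquad\|\pi\|\le-a^-,\qquad\|h\|\le b.$$
The *depth* $\beta(S)$ is the infimum of $b+a^+-a^-$ over all contractions, or $\infty$ if there are none.

We identify $i$ with the cycle $i(1)\in\hat S_0$.

Now let $S=S(X,F)$ with $X$ contractible. For $c\in\hat S_q$, let $\varepsilon(c)$ be the augmentation of its coefficient in $S_0$. Then $\varepsilon D=0$. Define
$$\Upsilon(S)=\inf\{|z|_\mu:\ z\in\hat S_0,\ Dz=0,\ \varepsilon(z)=1\}.$$
Such $z$ exist: start with a point $c_0$ and solve $\partial c_{j+1}=\mathsf Nc_j$ successively. Thus $0\le\Upsilon(S)\le\sup F$.

**Lemma 3.2.** *Let $(i,\pi,h)$ be a contraction of $S=S(X,F)$ of type $(a^-,a^+,b)$.*

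1. *$a^-\le\Upsilon(S)\le a^+$.*
2. *If $y\in\hat S_q$, $Dy=0$ and $\varepsilon(y)=0$, then $y=Dhy$.*
3. *For every $\eta>0$ there is a contraction of type $(\Upsilon(S),\Upsilon(S)+\eta,\beta(S)+\eta)$.*

*Proof.* Every cycle $z\in\hat S_0$ satisfies $z=i\pi z+Dhz$, so $\varepsilon(z)=\varepsilon(i)\,\pi z$. Some cycle has $\varepsilon(z)=1$. Hence $\varepsilon(i)=1$, and $\pi=\varepsilon$ on cycles in $\hat S_0$. This gives (1). Multiplying by a power of $u$ gives (2).

For (3), write $\Upsilon=\Upsilon(S)$, and choose a cycle $i'\in\hat S_0$ with $\varepsilon(i')=1$ and $|i'|_\mu\le\Upsilon+\eta$. By the definition of $\Upsilon$, it does not lie in the subspace
$$\{c\in\hat S_0:|c|_\mu<\Upsilon\}+D\hat S_1 .$$
Choose a linear functional that vanishes on this subspace and equals $1$ on $i'$. Levels are bounded, so the functional kills every series that starts at a sufficiently high power of $u$. It therefore defines an operator $\pi'$ with $\delta\pi'=0$ and $\|\pi'\|\le-\Upsilon$.

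By (2), $i+i'$ is a boundary, so $\pi'i=\pi i'=1$. Put
$$h'=hi'\pi+(1+i'\pi')h.$$
Then
$$\delta h'=(1+i\pi)i'\pi+(1+i'\pi')(1+i\pi)=1+i'\pi',$$
and $\|h'\|\le b+a^+-a^-+\eta$. Starting from a contraction that nearly attains $\beta(S)$ proves (3). ∎

### 3.2. Products

**Lemma 3.3.** *Suppose $S=S(X,F)$ and $S'=S(X',F')$ have finite depth, with $X$ and $X'$ contractible. Then $S''=S(X\times X',F+F')$ satisfies*
$$\Upsilon(S'')=\Upsilon(S)+\Upsilon(S'),\qquad\beta(S'')\le\max\{\beta(S),\beta(S')\}.$$

*Proof.* For an operator $A=\sum A_mu^m$, define
$$A^\sharp=\sum_m\big(A_m\otimes(\tau')^m\big)u^m,$$
where $\tau'$ is the involution of $S'$. This respects composition and bounds on $\|\cdot\|$.

Since $u$ is central, $\delta A$ is the commutator of $A$ with $\partial+u\tau$. On a tensor product with $S'$, the corresponding operator is $(\partial+u\tau)^\sharp+1\otimes\partial'$. Its last term commutes with $A^\sharp$. Hence $\delta(A^\sharp)=(\delta A)^\sharp$.

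Take contractions $(i,\pi,h)$ and $(i',\pi',h')$ as in Lemma 3.2(3), and set
$$I=i^\sharp i',\qquad\Pi=\pi'\pi^\sharp,\qquad H=h^\sharp+i^\sharp h'\pi^\sharp .$$
Then $\delta H=1+I\Pi$. Writing $a=\Upsilon(S)+\Upsilon(S')$ and $b=\max\{\beta(S),\beta(S')\}$, we have a contraction of $S\otimes S'$ of type $(a,a+2\eta,b+2\eta)$.

To transfer it to $S''$, cover $X\times X'$ by the invariant open sets $\{F\in J,\ F'\in J'\}$, where $J,J'$ are open intervals of length $\eta/2$. Let $\rho$ be the standard retraction onto chains subordinate to this cover [Hat02, Proposition 2.21]. Both $\rho$ and its homotopy to the identity commute with the involution, and neither enlarges the image of a simplex.

Let $\alpha:S''\to S\otimes S'$ be $\rho$ followed by the Alexander–Whitney map, and let $\gamma:S\otimes S'\to S''$ be the shuffle map. The Eilenberg–Zilber maps and homotopy are natural. They are therefore equivariant, and they carry a simplex $(\sigma,\sigma')$ to chains over $\operatorname{im}\sigma\times\operatorname{im}\sigma'$. We obtain an equivariant $T$ with
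$$\delta T=1+\gamma\alpha,\qquad\|\gamma\|\le0,\qquad\|\alpha\|\le\eta,\qquad\|T\|\le\eta.$$
Thus $(\gamma I,\Pi\alpha,T+\gamma H\alpha)$ is a contraction of $S''$ of type $(a-\eta,a+2\eta,b+3\eta)$. Apply Lemma 3.2(1) and let $\eta\to0$. ∎

### 3.3. Spaces that contract cheaply

The next argument is the usual homological perturbation series.

**Lemma 3.4.** *Suppose a homotopy $H_s$, not necessarily equivariant, contracts $X$ to a point $x_0$ with $F(x_0)=0$. Suppose also that $F\circ H_s\le F+\ell$, where $0\le\ell\le\mu$. Then $S=S(X,F)$ has $\Upsilon(S)=0$ and $\beta(S)\le\ell$.*

*Proof.* Let $i_0(1)=x_0$. The homotopy gives a linear map $h_0$ with $\partial h_0+h_0\partial=1+i_0\varepsilon$ and $\|h_0\|\le\ell$. Therefore
$$\delta h_0=1+i_0\varepsilon+\theta,\qquad\theta=u(\tau h_0+h_0\tau),\qquad\|\theta\|\le\ell-\mu\le0 .$$
Both $h_0$ and $\theta$ take values in the subcomplex $\ker\varepsilon$. On this subcomplex, $1+\theta=\delta h_0$ commutes with $D$. Hence $h_1=h_0\sum_{j\ge0}\theta^j$ satisfies $\delta h_1=1$ there, and $\|h_1\|\le\ell$.

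Put $i=i_0+h_1Di_0$ and $h=h_1(1+i\varepsilon)$. Then $Di=0$ and $\delta h=1+i\varepsilon$. Since $\|Di_0\|\le-\mu$, we have $\|i\|\le0$. So $(i,\varepsilon,h)$ is a contraction of type $(0,0,\ell)$. ∎

## 4. The function $\Upsilon$

For a domain $(U,g)$, let $\Upsilon_K(U,g;\mu)$ and $\beta_K(U,g;\mu)$ be the invariants of $S(X(U),F_K)$. The first is non-decreasing in $K$ and non-increasing in $\mu$. Define
$$\Upsilon(U,g;\mu)=\lim_{K\to\infty}\Upsilon_K(U,g;\mu),\qquad\Upsilon(\mu)=\Upsilon(M,g;\mu).$$
We omit $g$ when it is clear. Directly from the definitions, $\Upsilon$ is non-decreasing in $g$, and
$$\Upsilon(U,s^2g;\mu)=s^n\,\Upsilon(U,g;s^{-n}\mu).\tag{4.1}$$
We often write $\mu=t^{-n}$, so that $1/t$ is a length.

### 4.1. Bounded depth and additivity

**Proposition 4.1.** *For every domain $U$, we have $\sup_{K,\mu}\beta_K(U;\mu)<\infty$ and $\Upsilon(U;\mu)<\infty$. If $\Gamma$ cuts $U$ into $U_1,\dots,U_l$, then*
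$$0\le\Upsilon(U;\mu)-\sum_j\Upsilon(U_j;\mu)\le|\Gamma|.\tag{4.2}$$
*If $U$ lies in a Euclidean cube of side $r$, then*
$$\Upsilon(U;t^{-n})\le C(n)\,r^{n+1}t.\tag{4.3}$$

*Proof.* If $F\le F'\le F+c$, a contraction of type $(a^-,a^+,b)$ for $F$ has type $(a^-,a^++c,b+c)$ for $F'$. So, whenever the pieces have finite depth, (2.1) and Lemma 3.3 give (4.2) for $\Upsilon_K$, together with
$$\beta_K(U;\mu)\le\max_j\beta_K(U_j;\mu)+2|\Gamma|.\tag{4.4}$$

Work first in a chart where $g$ is uniformly comparable to the Euclidean metric. Let $B(r)$ be the supremum of the depths of domains contained in coordinate cubes of side $r$. On such a domain, the homotopy $E\mapsto E\cap\{x_1>s\}$ increases $F_K$ by at most $Cr^n$. If $Cr^n\le\mu$, Lemma 3.4 gives $\Upsilon_K=0$ and $B(r)\le Cr^n$.

For any $r$, cutting into $2^{n+1}$ cubes and using (4.4) gives
$$B(r)\le B(r/2)+Cr^n .$$
Since $n\ge1$, summing yields $B(r)\le Cr^n$, with $C$ independent of $K$ and $\mu$.

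Cutting directly into cubes of side comparable to $1/t$, small enough for Lemma 3.4, gives $\Upsilon_K\le Cr^{n+1}t$. Finally, every domain can be cut into finitely many domains of the kind just treated, and the remaining claims follow. ∎

### 4.2. Euclidean domains

The next proof parallels the packing argument of [LMN18].

**Lemma 4.2.** *There is $\kappa=\kappa(n)>0$ with the following property. If congruent copies of a bounded open convex polytope $T$ tile $\mathbb R^{n+1}$, then*
$$0\le\kappa t\operatorname{vol}(T)-\Upsilon(T;t^{-n})\le|\partial T|.$$

*Proof.* By (4.1), assume $t=1$. Cut a cube $Q_\Lambda$ of large side $\Lambda$ along the tiling. There are $O(\Lambda^n)$ incomplete tiles, and each has bounded $\Upsilon$ by (4.3). By (4.2), every limit point of $\Lambda^{-n-1}\Upsilon(Q_\Lambda;1)$ as $\Lambda\to\infty$ lies between
$$\frac{\Upsilon(T;1)}{\operatorname{vol}T}\quad\text{and}\quad\frac{\Upsilon(T;1)+|\partial T|}{\operatorname{vol}T}.$$
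Taking $T$ to be a large cube shows that the limit $\kappa$ exists. The stated inequalities follow.

It remains to see that $\kappa>0$. Let $\sum c_ju^j\in\hat S_0$ be a cycle for $Q_\Lambda$ with $\varepsilon(c_0)=1$. We claim that $c_1$ passes through a set of half volume. If it did not, the indicator of "more than half volume" would evaluate to $0$ on $\partial c_1$. It would also evaluate to $1$ on $\mathsf Nc_0=\partial c_1$, which consists of an odd number of complementary pairs.

By the relative isoperimetric inequality, $F_K\ge c\Lambda^n$ on sets of half volume when $K$ is large. Thus $\Upsilon(Q_\Lambda;1)\ge c\Lambda^n-1$, which is positive for large $\Lambda$. ∎

Call an open set $U\subset\mathbb R^{n+1}$ *$(A,r)$-regular* if it lies in a ball of radius $Ar$ and, for each $\rho\le r$, its boundary is covered by $A(r/\rho)^n$ balls of radius $\rho$. We prove the following in §7.2.

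**Lemma 4.3.** *If $U$ is $(A,r)$-regular, then*
$$\big|\Upsilon(U;t^{-n})-\kappa t\operatorname{vol}(U)\big|\le C(n,A)\,r^n\log(2+rt).$$

### 4.3. The remainder on a closed manifold

Let $V=\operatorname{vol}(M)$, and define $R$ by
$$\Upsilon(t^{-n})=\kappa Vt+R(t).$$

**Proposition 4.4.** *There are $C,r_0>0$, depending on $(M,g)$, such that for $0<r\le r_0$ and $0<t\le t'$,*
$$|R(t)|\le C\big(tr^2+r^{-1}\log(2+t)\big),\tag{4.5}$$
$$|R(t')-R(t)|\le C\big((t'-t)r^2+r^{-1}\log(2+t')\big).\tag{4.6}$$
*If $g$ is flat, then $R$ is bounded.*

*Proof.* In the flat case, apply (4.2) and Lemma 4.2 to a Dirichlet fundamental domain.

In general, take a maximal $r$-separated set $\{x_j\}$, and put
$$Q_j=B(x_j,r)\setminus\bigcup_{l<j}\overline B(x_l,r).$$
This cuts $M$ into $O(r^{-n-1})$ cells along a set of area $O(r^{-1})$.

Consider one cell $Q=Q_j$ in normal coordinates at $x_j$, and write $\operatorname{vol}_0$ for Euclidean volume. The boundary of $Q$ lies in boundedly many geodesic spheres of radius $r$. So for $1\le\sigma\le3$, the sets $Q$, $\sigma Q\setminus\overline Q$ and $Q\setminus\sigma\overline Q$ are $(A,r)$-regular with a uniform $A$.

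On these sets, $g$ is Euclidean up to a factor $1+O(r^2)$. Monotonicity in the metric, (4.1) and Lemma 4.3 give, for each such set $U$,
$$\Upsilon(U,g;t^{-n})=\kappa t\operatorname{vol}_0(U)\big(1+O(r^2)\big)+O\big(r^n\log(2+t)\big).\tag{4.7}$$
Summing over the cells proves (4.5). This also proves (4.6) when $t'>2t$.

Now let $t'=st$ with $1\le s\le2$. We compare $(Q,s^2g)$ with dilates of $Q$. In normal coordinates, $|g(\sigma x)-g(x)|\le Cr^2(\sigma-1)$ for $x\in Q$. Put
$$\sigma_\pm=s\pm C_0(s-1)r^2 .$$
Choose $C_0$ large, and then $r_0$ so small that $C_0r_0^2\le1$. Then $1\le\sigma_\pm\le2s-1$, and
$$\sigma_-^2\,g(\sigma_-x)\le s^2g(x)\le\sigma_+^2\,g(\sigma_+x).$$
By monotonicity in the metric,
$$\Upsilon(\sigma_-Q,g;t^{-n})\le\Upsilon(Q,s^2g;t^{-n})\le\Upsilon(\sigma_+Q,g;t^{-n}).\tag{4.8}$$

For $\sigma=\sigma_\pm$, the set $\sigma Q\triangle Q$ lies within distance $C(s-1)r$ of $\partial Q$. Its volume is therefore $O((s-1)r^{n+1})$. Cut the common part $\sigma Q\cap Q$ out of both $\sigma Q$ and $Q$, and apply (4.7) to the two remaining pieces. This gives
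$$\Upsilon(\sigma Q,g;t^{-n})-\Upsilon(Q,g;t^{-n})=\kappa t(\sigma^{n+1}-1)\operatorname{vol}_0(Q)+O(r^{n+1}\mathcal E),$$
where $\mathcal E=(s-1)tr^2+r^{-1}\log(2+t)$.

Within the same error, we may replace $\sigma$ by $s$ and $\operatorname{vol}_0$ by $\operatorname{vol}_g$ on the right. Using (4.8) and summing over the cells, we get
$$\Upsilon(M,s^2g;t^{-n})-\Upsilon(M,g;t^{-n})=\kappa Vt(s^{n+1}-1)+O(\mathcal E).$$
By (4.1), this says $s^nR(st)=R(t)+O(\mathcal E)$. Finally, (4.5) gives $(1-s^{-n})R(t)=O(\mathcal E)$, and (4.6) follows. ∎

# Part 2. Main arguments

## 5. Proof of Theorem 1.3

By Proposition 4.1, fix $B\ge1$ with $\beta_K(M;\mu)<B$ for all $K$ and $\mu$. Fix $k$, and write
$$\phi=\phi_k,\qquad\phi^K(\mu)=\Upsilon_K(M;\mu)+(k+1)\mu .$$
Then $\phi^K$ increases to $\phi$ pointwise. For $S=S(X(M),F_K)$, Lemma 3.2 and the definition of $\Upsilon_K$ give two facts.

**(F1)** Every cycle $y\in\hat S_q$ with $\varepsilon(y)=0$ equals $Db$ for some $b$ with $|b|_\mu\le|y|_\mu+B$.

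**(F2)** $\phi^K(\mu)$ is the infimum of $|w|_\mu$ over cycles $w\in\hat S_{k+1}$ with $\varepsilon(w)=1$.

Split a series as $c=c^-+c^+$, where $c^-$ contains the negative powers of $u$ and $c^+$ the others. Then:

**(F3)** $|c^-|_\mu$ is non-decreasing in $\mu$, and $|c^+|_\mu$ is non-increasing in $\mu$.

### 5.1. The obstructions

Represent $z\in H_k(\mathcal Z^L_K)$ by a tower $c_0,\dots,c_k$. Then $y=\mathsf Nc_k\in\hat S_k$ is a cycle with $\varepsilon(y)=0$, and $|y|_\mu\le L$ for every $\mu$.

Suppose $\phi^K(\nu)>L+B$. Use (F1) to choose $b$ with $Db=y$ and $|b|_\nu\le L+B$, and set
$$e_\nu(z)=\varepsilon(b).$$
By (F2), this does not depend on $b$. Changing the representative of $z$ changes $y$ by $D(\mathsf Nf)$, where $f$ is a chain of level at most $L$. Since $\varepsilon(\mathsf Nf)=0$, the map $e_\nu$ is a well-defined linear functional on $H_k(\mathcal Z^L_K)$.

### 5.2. Gluing the fillings

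**Proposition 5.1.** *Let $L\geq 0$ and $L'\ge L+B+2$, and suppose $N=\mathrm w_k(L+B+2,L')$ is finite. There is a linear map $\Theta:H_k(\mathcal Z^L)\to\mathbb Z_2^N$ whose kernel vanishes in $H_k(\mathcal Z^{L'+B+4})$. If $N\ge1$, its first coordinate is $\langle\bar\lambda^k,\cdot\rangle$.*

*Proof.* Put $L''=L'+B+2$.

**Step 1. Choice of constants.** Between each two consecutive wells among the $N$ counted, choose a *separator* $\nu_l$ with $\phi(\nu_l)>L'$.

Cover the compact set $\mathcal Z^{L''+1}$ by finitely many open balls of $X(M)/\tau$ over which the double cover is trivial. Let $m_0$ be their number. Then $\bar\lambda^{m_0}=0$ on their union.

Choose a compact interval $[\mu_-,\mu_+]\subset(0,\infty)$ containing the separators, with
$$(m_0+k+1)\mu_-\le1,\qquad\mu_+>L''.$$
In it choose a finite *net* that contains the endpoints and the separators, with gaps at most $1/(2k+2)$. Now fix $K$ so large that:

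- $\phi^K\ge\phi-\frac12$ on the net;
- $\mathcal Z^{L''+1}_K$ lies in the union of the $m_0$ balls;
- Lemma 2.1 applies at level $L''+1$, in dimension $k+1$, with $\eta=1$.

For $\mu\in[\mu_-,\mu_+]$, let $\mu^*$ be the first net point with $\mu^*\ge\mu$. Since $\Upsilon_K$ is non-increasing,
$$\phi^K\le\phi^K(\mu)+\tfrac12\ \text{ on }[\mu,\mu^*],\qquad\phi(\mu^*)\le\phi^K(\mu)+1.\tag{5.1}$$

Finally, refine the net to a grid $\mu_-=\mu_0<\dots<\mu_J=\mu_+$ such that, for $c\in\hat S_{k+1}$ and $a\ge0$,
$$|c|_{\mu_j}\le a\quad\Longrightarrow\quad|c|_{\mu_{j\pm1}}\le a+1.\tag{5.2}$$
This is possible because only the powers $u^m$ with $-k-1\le m\le\sup F_K/\mu_-$ can contribute a positive level.

Set
$$\Theta=\big(\langle\bar\lambda^k,\cdot\rangle,e_{\nu_1},\dots,e_{\nu_{N-1}}\big),$$
or $\Theta=0$ if $N=0$. Let $z\in\ker\Theta$. Represent it by a tower $c_0,\dots,c_k$ in $\{P\le L\}$, and put $y=\mathsf Nc_k$.

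**Step 2. One filling for each slope.** For $j\ge1$, use (F1) to choose $b_j\in\hat S_{k+1}$ with
$$Db_j=y,\qquad|b_j|_{\mu_j}\le L+B.$$
For $j=0$, the same conditions hold for the explicit choice
$$b_0=\sum_{l=0}^kc_lu^{l-k-1}.$$
We have $\varepsilon(b_0)=\langle\bar\lambda^k,z\rangle$. Since $\mu_J>L+B$, the series $b_J$ has no negative powers of $u$, so $\varepsilon(b_J)=0$.

Suppose $\varepsilon(b_j)$ differs from the value at a neighboring index. The sum of the two fillings is then a cycle with $\varepsilon=1$. By (5.2), (F2) and (5.1),
$$\phi^K(\mu_j)\le L+B+1,\qquad\phi(\mu_j^*)\le L+B+2.\tag{5.3}$$

**Step 3. Removing the obstructions.** If $N=0$, then (5.3) is impossible, so every $\varepsilon(b_j)$ vanishes.

If $N\ge1$, then $\varepsilon(b_j)=0$ at both ends of the grid and at the separators, because $\Theta(z)=0$. Consider a maximal run $j_1\le j\le j_2$ of indices with $\varepsilon(b_j)=1$. Both $j_1$ and $j_2$ satisfy (5.3), and there is no separator in $[\mu_{j_1},\mu_{j_2}^*]$. So $\mu_{j_1}^*$ and $\mu_{j_2}^*$ lie in the same component of $\{\phi\le L'\}$. Together with (5.1), this shows that $\phi^K(\mu_j)\le L'$ throughout the run.

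For each $j$ in a run, add to $b_j$ a cycle with $\varepsilon=1$ supplied by (F2). In all cases we now have
$$Db_j=y,\qquad\varepsilon(b_j)=0,\qquad|b_j|_{\mu_j}\le L'+1\qquad(0\le j\le J).$$

**Step 4. A single filling for all slopes.** By (5.2) and (F1), there are $f_0,\dots,f_{J-1}$ with
$$Df_l=b_l+b_{l+1},\qquad|f_l|_{\mu_l}\le L''.$$
Define
$$b=b_j+\sum_{l<j}D(f_l^+)+\sum_{l\ge j}D(f_l^-).$$
The expressions for $j$ and $j+1$ differ by $b_j+b_{j+1}+Df_j=0$. Hence $b$ does not depend on $j$. Clearly $Db=y$. Applying (F3) to the $j$-th expression gives
$$|b|_{\mu_j}\le L''\qquad\text{for every }j.$$

**Step 5. Conclusion.** Since $\mu_J>L''$, the series $b$ has no negative powers of $u$. Write $b=\sum_{m\ge0}c_{k+1+m}u^m$. The equation $Db=\mathsf Nc_k$ says that these chains continue the original tower. The bound at $\mu_0$ gives
$$|c_{k+1+m}|\le L''+m\mu_0\le L''+1\qquad(0\le m<m_0).$$
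By (2.2), in $H_k(\mathcal Z^{L''+1}_K)$ we have
$$z=\bar\lambda^{m_0}\frown[\bar c_{k+m_0}]=0.$$
Lemma 2.1 moves a chain bounded by $\bar c_k$ into $\mathcal Z^{L''+2}$, keeping its boundary fixed. ∎

### 5.3. One sweepout for each well

**Proposition 5.2.** *Let $L\geq 0$ and $L'\ge L+2$, and let $N\le\mathrm w_k(L,L'+B)$ be a positive integer. Then $H_k(\mathcal Z^{L+2})$ contains $N$ classes that are linearly independent in $H_k(\mathcal Z^{L'})$ and on each of which $\bar\lambda^k$ is nonzero.*

*Proof.* Choose $\mu_1<\nu_1<\mu_2<\dots<\nu_{N-1}<\mu_N$ with $\phi(\mu_l)\le L$ and $\phi(\nu_l)>L'+B$. Fix $K_1$ such that $\phi^{K_1}(\nu_l)>L'+B$ for all $l$. The functionals $e_{\nu_l}$ are then defined on $H_k(\mathcal Z^{L'}_{K_1})$.

For $K\ge K_1$, (F2) gives cycles $w_l\in\hat S_{k+1}$ with $\varepsilon(w_l)=1$ and $|w_l|_{\mu_l}\le L+1$. This bound holds for $F_K$, and hence for $F_{K_1}$.

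The coefficients of $w_l^-$ form a tower in $\{F_K\le L+1\}$. Its top chain $c$ defines a class $z_l$ with $\langle\bar\lambda^k,z_l\rangle=1$. Moreover,
$$D(w_l^-)=D(w_l^+)=\mathsf Nc,\qquad\varepsilon(w_l^-)=1,\qquad\varepsilon(w_l^+)=0.$$
By (F3), we may compute $e_{\nu_j}(z_l)$ from $w_l^-$ when $j<l$, and from $w_l^+$ when $j\ge l$. The values are $1$ and $0$ respectively. Thus $z_1,\dots,z_N$ are independent in $H_k(\mathcal Z^{L'}_{K_1})$.

For large $K$, Lemma 2.1 moves these cycles into $\mathcal Z^{L+2}$ by a homotopy of size less than $1/K_1$. This homotopy stays in $\mathcal Z^{L+2}_{K_1}$. Since $\mathcal Z^{L'}\subset\mathcal Z^{L'}_{K_1}$, the resulting classes are independent in $H_k(\mathcal Z^{L'})$. ∎

Both $\operatorname{rk}_k(a,b)$ and $\mathrm w_k(a,b)$ are non-decreasing in $a$ and non-increasing in $b$. Propositions 5.1 and 5.2 therefore prove Theorem 1.3 with $C=B+4$. ∎

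*Proof of Corollary 1.4.* Proposition 5.1 with $N=0$ and Proposition 5.2 with $N=1$ give
$$\inf\phi_p-B-2\le\omega_p\le\inf\phi_p+2.$$
The function $\hat\omega(x)=\inf_\mu\big(\Upsilon(\mu)+(x+1)\mu\big)$ is non-decreasing and concave, and $\hat\omega\sim W$ by the Weyl law. Its one-sided derivatives at $x$ lie between its difference quotients over $[(1-\eta)x,x]$ and $[x,(1+\eta)x]$. Letting $x\to\infty$ and then $\eta\to0$ shows that they are asymptotic to $W'(x)$. Integrating from $p$ to $q$ finishes the proof. ∎

## 6. Proof of Theorem 1.1

We first show that wells of $\phi_k$ are separated only by low barriers.

**Lemma 6.1.** *Let $L\ge2$ and $k\ge0$. If $\phi_k\le L$ at both endpoints of a compact interval in $(0,\infty)$, then $\phi_k\le L+CL^{1/5}\log L$ on that interval, with $C=C(M,g)$. If $g$ is flat, the bound is $L+C$.*

*Proof.* Write
$$\phi_k(t^{-n})=\psi(t)+R(t),\qquad\psi(t)=\kappa Vt+(k+1)t^{-n}.$$
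The function $\psi$ is convex, so the flat case follows from the boundedness of $R$.

In general, let the endpoints correspond to $t_1<t_2$, and let $t\in[t_1,t_2]$. Using (4.5) with a small fixed $r$ gives $\Upsilon(t_2^{-n})\ge\frac12\kappa Vt_2-C$. Hence $t_2\le CL$.

Let $t_*$ be the minimum point of $\psi$, so that
$$\psi'(v)=\kappa V\big(1-(t_*/v)^{n+1}\big).$$
Put $t'=t_2$ if $t\ge t_*$, and $t'=t_1$ otherwise. As $v$ moves from $t$ to $t'$, the value $\psi(v)$ increases, and $|\psi'(v)|\ge\kappa V|v-t|/t_2$. Therefore
$$\psi(t')-\psi(t)\ge c\,(t'-t)^2/L,$$
with $c>0$ independent of $k$. By (4.6), for every $r\le r_0$,
$$\begin{aligned}\phi_k(t^{-n})&\le L-\frac{c\,(t'-t)^2}{L}+C|t'-t|r^2+\frac{C\log L}{r}\\&\le L+CLr^4+\frac{C\log L}{r}.\end{aligned}$$
Choose $r=r_0L^{-1/5}$. ∎

*Proof of Theorem 1.1.* Apply Lemma 6.1 at level $L+B+2$. It gives $L'\ge L+B+2$ such that
$$L'\le L+CL^{1/5}\log L,\qquad\mathrm w_k(L+B+2,L')\le1\quad\text{for all }k.$$
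In the flat case, $L'\le L+C$.

If $z\in H_k(\mathcal Z^L;\mathbb Z_2)$ vanishes in $\mathcal Z$, then $\langle\bar\lambda^k,z\rangle=0$. So $z$ lies in the kernel of the map $\Theta$ of Proposition 5.1, and it vanishes in $\mathcal Z^{L_1}$, where $L_1=L'+B+4$. This proves the theorem for $\mathbb Z_2$.

For integer coefficients, let $C_1$ bound the areas of the level sets of a Morse function $\xi$. The homotopy $E\mapsto E\cap\{\xi>s\}$ contracts $\{P\le L_1\}$ inside $\{P\le L_1+C_1\}$. This settles $k=0$.

Let $k\ge1$, and let $z\in H_k(\mathcal Z^L;\mathbb Z)$ vanish in $\mathcal Z$. Its mod 2 reduction vanishes in $\mathcal Z^{L_1}$, so $z=2z'$ there. The class $2z'$ is the projection of the transfer of $z'$ to $\{P\le L_1\}$. It therefore vanishes in $\mathcal Z^{L_1+C_1}$. ∎

*Proof of Corollary 1.2.* If $\langle\bar\lambda^k,z\rangle=0$, then $z$ vanishes in $\mathcal Z$, and Theorem 1.1 gives $\mathbf L^\delta(z)=0$.

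Otherwise $\omega_k\le\mathbf L^\delta(z)\le L$. For $0<\eta<1$, choose $z'\in H_k(\mathcal Z^{\omega_k+\eta})$ with $\langle\bar\lambda^k,z'\rangle=1$. Theorem 1.1, applied to $z+z'$ at level $L+1$, gives $\mathbf L^\delta(z)\le\omega_k+\eta$. ∎

## 7. Technical ingredients

### 7.1. Proof of Lemma 2.1

For a Morse function $\xi$ on $M$ and sets $E,G$, put
$$H_s(E,G)=(G\cap\{\xi<s\})\cup(E\cap\{\xi>s\}).$$
This is a path from $E$ to $G$ that stays within distance $\operatorname{vol}(E\triangle G)$ of both. It is continuous in all variables and commutes with simultaneous complementation.

**Claim.** *Given $L$ and $\eta>0$, there is $\rho>0$ such that every subset of $\mathcal Z^L$ of diameter at most $\rho$ contracts within a subset of $\mathcal Z^{L+\eta}$ of diameter at most $\eta$.*

By compactness, it suffices to work near a fixed $G$ with $P(G)\le L$. Embed $M$ in a Euclidean space. For almost every linear function, its restriction $\xi$ to $M$ is Morse. By Fubini's theorem, we may also require that its tangential gradient is nonzero almost everywhere on the reduced boundary of $G$. Then the perimeter measure $P(G;\cdot)$ gives no mass to any level set of $\xi$.

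It is enough to prove that if $E_j\to G$, $P(E_j)\le L$ and $s_j\to s$, then
$$\limsup_jP\big(H_{s_j}(E_j,G)\big)\le L.\tag{7.1}$$
Let $d_j$ be the trace of the indicator of $E_j\triangle G$ on $\{\xi=s_j\}$, taken from below. The triangle inequality for traces gives
$$P\big(H_{s_j}(E_j,G)\big)\le P(G;\xi<s_j)+P(E_j;\xi\ge s_j)+\int_{\{\xi=s_j\}}d_j .$$

Fix a small $\epsilon>0$. Choose a smooth cutoff $0\le\zeta\le1$ supported in $\{|\xi-s|<\epsilon\}$ and away from the critical points of $\xi$. We require $\zeta=1$ on $\{|\xi-s|\le\epsilon/2\}$ outside the $\epsilon$-balls about the critical points. Inside those balls, level sets of $\xi$ have area at most $C\epsilon^n$.

Apply the Gauss–Green formula to $(E_j\triangle G)\cap\{\xi<s_j\}$ and the field $\zeta\nabla\xi/|\nabla\xi|$. Since $\operatorname{vol}(E_j\triangle G)\to0$, we get
$$\int_{\{\xi=s_j\}}d_j\le P(E_j;s-\epsilon<\xi<s_j)+P(G;|\xi-s|<\epsilon)+C\epsilon^n+o(1).$$
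Lower semicontinuity of perimeter gives
$$P(E_j;\xi>s-\epsilon)\le L-P(G;\xi<s-\epsilon)+o(1).$$
Combining the three inequalities bounds the left side of (7.1) by
$$L+2P(G;|\xi-s|\le\epsilon)+C\epsilon^n.$$
Letting $\epsilon\to0$ proves (7.1), and hence the claim.

Now subdivide $Y$ until each simplex has image of diameter at most $1/K$. Keep $\Phi$ on $Y_0$, and send every other vertex to a nearest point of $\mathcal Z^L$. Extend over the skeleta by applying the claim $k$ times, allowing an increase of $\eta/k$ in area each time. The successive diameter bounds are chosen in reverse order, so they depend only on $L$, $k$ and $\eta$.

For large $K$, this gives $\Phi':Y\to\mathcal Z^{L+\eta}$, equal to $\Phi$ on $Y_0$ and uniformly as close to $\Phi$ as we wish. Joining nearby lifts of $\Phi$ and $\Phi'$ by $H_s$ gives the required homotopy. ∎

### 7.2. Proof of Lemma 4.3

Put $\rho=\min\{r,1/t\}$, and use nested grids of open cubes with sides $2^j\rho$, $j\ge0$. Consider the maximal cubes contained in $U$. The parent of each meets $\partial U$, so at most $C(r/\sigma)^n$ of them have side $\sigma$. Their total boundary area is therefore at most $Cr^n\log(2+rt)$. By Lemma 4.2, the sum of their values of $\Upsilon$ differs from $\kappa t$ times their total volume by at most this amount.

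Apart from faces of the grid, the rest of $U$ lies in at most $C(r/\rho)^n$ cubes of side $\rho$. On each such piece, both $\Upsilon$ and $\kappa t\operatorname{vol}$ are at most $C\rho^{n+1}t\le C\rho^n$, by (4.3). These pieces and their faces contribute $O(r^n)$ in total. The lemma now follows from (4.2). ∎
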